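\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{ithm}[subsection]{Theorem}
\newtheorem{icor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[equation]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathscr S}
\newcommand{\bL}{\mathbf L}
\newcommand{\Fil}{\mathrm{Fil}}

\begin{document}

\title{On the period map for cubic fourfolds over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

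\begin{abstract}
We determine the image of the period map for smooth cubic fourfolds in every characteristic. The moduli stack of oriented smooth cubic fourfolds over $\Z$ is the complement of two special divisors in the integral model of an orthogonal Shimura variety. Over $\C$, this is the theorem of Voisin, Laza and Looijenga. We deduce a criterion for good reduction of cubic fourfolds over any discrete valuation ring, and we identify the ring of integral invariants of cubic forms in six variables with a ring of integral automorphic forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} The aim of this paper is to decide which points of the integral model of a certain orthogonal Shimura variety are periods of smooth cubic fourfolds. We work over $\Z$ and exclude no prime.

Over the complex numbers, the answer is known. Voisin \cite{Vo} proved that the period map is an open immersion. Hassett \cite{Ha} singled out two divisors, of discriminants $2$ and $6$, which the image misses, and conjectured that it misses nothing else. This was proved by Laza \cite{La} and by Looijenga \cite{Lo}. Both proofs depend on a study of degenerate cubics and their limit Hodge structures.

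Less is known in mixed characteristic. Madapusi Pera \cite[\S 6.13]{MP1} extended the period map to an \'etale morphism over $\Z[1/2]$, and so proved the Tate conjecture for cubic fourfolds in odd characteristic. Gatine \cite{Ga} has recently applied this morphism to good reduction in families. The theorem of Laza and Looijenga spreads out to all but finitely many primes, but this says nothing about any given prime. As far as we know, the image had not been determined at any specified prime. To know the image is to have a criterion for good reduction. For K3 surfaces, criteria of this kind were obtained in \cite{Ma}, \cite{LM} by using semistable models and the minimal model program. These tools are not available for fourfolds in mixed characteristic, and we will not need them.

\subsection{} We now give the statements. Let
\[
L=A_2\oplus E_8^{\oplus 2}\oplus U^{\oplus 2},\qquad Q(x)=(x,x)/2,
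\]
be the primitive cohomology lattice of a complex cubic fourfold. It has signature $(20,2)$, and $L^\vee/L\simeq \Z/3$. Let $D$ be one of the two components of
\[
\{w\in \PP(L_\C)\ |\ (w,w)=0,\ (w,\bar w)<0\}.
\]
Let $\Gamma$ be the group of isometries of $L$ which preserve $D$ and act trivially on $L^\vee/L$, and let $\Gamma_1\subset\Gamma$ be the subgroup of determinant $1$. The Shimura stack $[\Gamma_1\backslash D]$ has a canonical regular model $\sS$ over $\Z$ (see \S\ref{ss:model}). Consider the hyperplanes $x^\perp\subset D$ with
\[
x\in L^\vee,\ Q(x)=1/3,\qquad \text{respectively}\qquad x\in L,\ Q(x)=1.
\]
Their images are divisors defined over $\Q$. We denote the Zariski closures of these divisors in $\sS$ by $\cZ_2$, respectively $\cZ_6$. A point of $\sS$ lies on one of them exactly when its Kuga--Satake abelian variety has a special quasi-endomorphism of the corresponding type (see \ref{special}).

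Let $\cC$ be the moduli stack of smooth cubic fourfolds over $\Z$. The determinant of the primitive cohomology gives an \'etale double cover $\cM\to \cC$, the stack of \emph{oriented} cubic fourfolds.

\begin{ithm}\label{thmA}
The period map extends to an open immersion $\iota:\cM\to\sS$ over $\Z$, which gives an isomorphism
\[
\cM\xrightarrow{\ \sim\ }\sS\smallsetminus(\cZ_2\cup\cZ_6).
\]
\end{ithm}

This yields a criterion of N\'eron--Ogg--Shafarevich type. It has no hypothesis on the characteristics or on the ramification, and it involves no extension of the base.

\begin{ithm}\label{thmB}
Let $\cO$ be a discrete valuation ring with fraction field $K$, let $\ell$ be a prime invertible in $\cO$, and let $X\subset \PP^5_K$ be a smooth cubic fourfold. Then $X$ is isomorphic to the generic fiber of a smooth cubic in $\PP^5_\cO$ if and only if:
\begin{itemize}
\item[(1)] $H^4(X_{\bar K},\Q_\ell)$ is unramified, and
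\item[(2)] the specialization of the period point of $X$, which exists by {\rm (1)}, does not lie on $\cZ_2\cup\cZ_6$.
\end{itemize}
If the residue field is finite and no eigenvalue of Frobenius on $H^4_{\rm prim}(X_{\bar K},\Q_\ell(2))$ is a root of unity, then {\rm (1)} implies {\rm (2)}.
\end{ithm}

Next, let $R=\bigoplus_k R_{2k}$ be the ring of ${\rm SL}_6$-invariants, with integer coefficients, of cubic forms in six variables. Let $\omega$ be the automorphic line bundle on $\sS$. Denote by
\[
M_k\subset H^0(\sS\smallsetminus\cZ_2,\omega^{k})
\]
the group of those sections which, as meromorphic forms on $D$, are invariant under all of $\Gamma$. The following is the integral form of a theorem of Looijenga \cite{Lo}.

\begin{ithm}\label{thmC}
The period map induces an isomorphism of graded rings $\bigoplus_{k\geq 0} R_{2k}\simeq \bigoplus_{k\geq 0} M_k$.
\end{ithm}

Finally, here are two applications over finite fields. Part (b) is due to Madapusi Pera for odd $p$, and the case that we add is $p=2$.

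\begin{icor}\label{corD}
Let $p$ be any prime.
\begin{itemize}
\item[(a)] Suppose that $1\leq h\leq 10$, or that $h=11$ and $p\equiv 1 \bmod 3$. Then there is a smooth cubic fourfold over $\bar\F_p$ whose $H^4_{\rm cris}$ has slopes $2-1/h$, $2$, $2+1/h$, with multiplicities $h$, $23-2h$, $h$.
\item[(b)] The Tate conjecture holds for smooth cubic fourfolds over finite fields of characteristic $p$.
\end{itemize}
\end{icor}

Laza and Looijenga also identify the complex points of $\cZ_6\smallsetminus\cZ_2$ with cubics that have simple singularities. We do not address this refinement in characteristic $p$.

\subsection{} The proof of Theorem \ref{thmA} has two steps.

We first show that $\iota$ is an open immersion. \'Etaleness of integral period maps is usually proved by comparing crystalline lattices, which is delicate for $p=2$ (see \cite{MP1}, \cite{KM}, \cite{IIK} for K3 surfaces). We make no such comparison. Since $\iota$ is birational and both stacks are regular, it is enough to show that $\iota$ does not contract a special fiber. Pappas \cite[\S\S 6.3, 7]{Pa} uses a similar device, namely a dimension count coming from versality, combined with normality, to compare two integral models of a Shimura variety. In our case, a contraction would produce a non-trivial family of ordinary cubics with constant $\ell$-adic cohomology. By an argument with weights, its $F$-isocrystal is then constant. The part of highest slope gives a horizontal generator of the Hodge bundle, and this contradicts the infinitesimal Torelli theorem.

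The second step determines the image. Smooth cubics are the complement of a hypersurface in a projective space, so the coarse space of $\cM$ is affine. Hence the complement of $\cM$ in $\sS$ has pure codimension one. It has no vertical component, because the fibers of $\sS$ are irreducible. It is therefore the closure of its generic fiber, which is known by the theorem of Laza and Looijenga. In this way, we never have to examine a degenerate cubic in characteristic $p$.

\subsection{} The paper is organized as follows. In \S 2 we give a criterion for open immersions and collect some facts about cubic fourfolds. In \S 3 we recall the properties of $\sS$ and extend the period map. Families with constant cohomology are the subject of \S 4. Theorems \ref{thmA} and \ref{thmC} are proved in \S 5, and Theorem \ref{thmB} and Corollary \ref{corD} in \S 6.

\subsection{Notations} The letters $p$ and $\ell$ denote distinct primes. We write $W(k)$ for the Witt vectors of a perfect field $k$, and $\phi$ for the semilinear Frobenius on crystalline cohomology. Base change is denoted by a subscript.

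\section{Preliminaries}

\subsection{A criterion for open immersions}

\begin{prop}\label{criterion}
Let $\cX$ be a separated Deligne--Mumford stack, smooth and of finite type over $\Z_{(p)}$. Let $S$ be a separated regular scheme, flat and of finite type over $\Z_{(p)}$. Let $j:\cX\to S$ be a morphism such that $j_\Q$ is a dense open immersion. Suppose that, for each generic point $\eta$ of $\cX_{\F_p}$:
\begin{itemize}
\item[(a)] $\cX$ is a scheme in a neighborhood of $\eta$, and
\item[(b)] $j(\eta)$ is a generic point of $S_{\F_p}$.
\end{itemize}
Then $j$ is an open immersion. If, in addition, the coarse space of $\cX$ is affine, then every irreducible component of $S\smallsetminus j(\cX)$ has codimension one.
\end{prop}

\begin{proof}
The map $\cO_{S,j(\eta)}\to\cO_{\cX,\eta}$ is a local homomorphism between discrete valuation rings with the same fraction field, so it is an isomorphism. Therefore $j$ is \'etale at all points of codimension $\leq 1$.

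Let $T\to\cX$ be an \'etale cover by a scheme. Locally, $T$ is a closed subscheme of some $\mathbb A^m_S$. It has codimension $m$, since $T\to S$ is generically \'etale. As $T$ and $S$ are regular, $T$ is locally defined by $m$ equations. The locus where $T\to S$ is not \'etale is the zero locus of their Jacobian determinant. This locus contains no point of codimension $\leq 1$, so it is empty by Krull's principal ideal theorem. Hence $j$ is \'etale.

It follows that the diagonal $\cX\to\cX\times_S\cX$ is finite and \'etale. It is an isomorphism over $\Q$, and its target is flat over $\Z_{(p)}$, so it has degree one everywhere. Thus $j$ is an \'etale monomorphism, that is, an open immersion.

In particular, $\cX$ is a scheme and is its own coarse space. The complement of a dense affine open subscheme of a separated Noetherian scheme has pure codimension one \cite[21.12.7]{EGA}. This gives the last assertion.
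\end{proof}

\subsection{Cubic fourfolds}

\begin{para}\label{hodge}
Let $f:X\to B$ be a family of smooth cubic fourfolds over any base. By \cite[Th.~1.5]{De1}, the sheaves $R^jf_*\Omega^i_{X/B}$ are locally free and commute with base change, and the Hodge--de Rham spectral sequence degenerates. The ranks are the same as over $\C$. In particular, $h^{4,0}=h^{2,1}=0$, $h^{3,1}=1$, and $H^4_{\rm dR}$ has rank $23$.

The next lemma is the infinitesimal Torelli theorem. We include a proof since we need it in characteristics $2$ and $3$.
\end{para}

\begin{lemma}\label{torelli}
Let $X\subset\PP=\PP^5$ be a smooth cubic over an algebraically closed field. Then $H^0(X,T_X)=0$, and the contraction map
\[
H^1(X,T_X)\otimes H^1(X,\Omega_X^3)\longrightarrow H^2(X,\Omega^2_X)
\]
is injective.
\end{lemma}

\begin{proof}
Let $\xi\in H^1(X,T_X(-3))$ be the class of the extension
\begin{equation}\label{normal}
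0\to T_X\to T_{\PP}|_X\to\cO_X(3)\to 0.
\end{equation}
Since $\Omega^4_X\simeq\cO_X(-3)$, we have $T_X(-3)\simeq\Omega^3_X$ and $(\wedge^2T_X)(-3)\simeq\Omega^2_X$. Also, $\wedge^2T_\PP\simeq\Omega^3_\PP(6)$. The second exterior power of (\ref{normal}), twisted by $\cO_X(-3)$, is therefore an exact sequence
\[
0\to\Omega^2_X\to\Omega^3_\PP(3)|_X\to T_X\to 0.
\]
Up to sign, its boundary maps are given by contraction with $\xi\in H^1(X,\Omega^3_X)$.

Bott's formula holds in every characteristic \cite[Th.~1.1]{De1}. It gives $H^i(\PP,\Omega^3_\PP(3))=0$ and $H^{i+1}(\PP,\Omega^3_\PP)=0$ for $i=0,1$. Hence $H^i(X,\Omega^3_\PP(3)|_X)=0$ for $i=0,1$, and the boundary maps
\[
H^0(X,T_X)\to H^1(X,\Omega^2_X)=0,\qquad H^1(X,T_X)\to H^2(X,\Omega^2_X)
\]
are injective. By (\ref{normal}) and the Euler sequence, $H^1(X,T_X)$ contains the $20$-dimensional space $H^0(X,\cO_X(3))/\mathfrak{pgl}_6$. So $\xi\neq0$, and $\xi$ spans $H^1(X,\Omega^3_X)$.
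\end{proof}

\begin{para}\label{moduli}
Let $H\subset\PP^{55}_\Z$ be the complement of the discriminant in the space of cubic forms, so that $\cC=[H/{\rm PGL}_6]$. This is a separated Deligne--Mumford stack \cite{Be}. It is smooth of relative dimension $20$ over $\Z$, with irreducible geometric fibers. Its tangent space at $X$ is the subspace of $H^1(X,T_X)$ that appeared above. We will use the following facts.
\begin{itemize}
\item[(C1)] The coarse space of $\cC$ is affine. Indeed, it is the quotient of the affine scheme $H$ by a reductive group \cite{Se}.
\item[(C2)] In every characteristic, the generic cubic fourfold has no non-trivial automorphism \cite{MM}. So, by (C1), $\cC$ is a scheme near the generic point of each fiber.
\item[(C3)] Call a cubic fourfold in characteristic $p$ \emph{ordinary} if the slopes of $H^4_{\rm cris}$ are $1$, $2$, $3$, with multiplicities $1$, $21$, $1$. The ordinary cubics contain a dense open substack of $\cC_{\F_p}$ \cite{Il}.
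\end{itemize}
\end{para}

\begin{para}
Let $P_\ell$ be the lisse sheaf on $\cC_{\Z[1/\ell]}$ given by the primitive part of $R^4f_*\Z_\ell(2)$. Its determinant is a quadratic character which does not depend on $\ell$ \cite{Sa}. The corresponding double covers glue to a finite \'etale cover $\cM\to\cC$ over $\Z$. An \emph{orientation} of a cubic fourfold is a lift to $\cM$.
\end{para}

\section{The Shimura variety}

\subsection{The integral model}\label{ss:model}

\begin{para}
Let $\mathsf K\subset{\rm SO}(L)(\hat\Z)$ be the subgroup which acts trivially on $L^\vee/L$. The Shimura stack for ${\rm SO}(L_\Q)$ of level $\mathsf K$ is defined over $\Q$. Since $L$ contains $U^{\oplus 2}$, its complex fiber is $[\Gamma_1\backslash D]$.

The lattice $L$ is maximal, and it is self-dual at every prime other than $3$. Let $\sS^{\rm sp}$ be the model over $\Z$ of the Shimura stack for ${\rm GSpin}(L)$, as in \cite[\S 4.4]{AGHM}. It carries the Kuga--Satake abelian scheme $A$. It is a $\Z/2$-gerbe over the model $\sS$ of the Shimura stack for ${\rm SO}(L)$. These models are due to Kisin \cite{Ki} for $p\geq5$, to Madapusi Pera \cite{MP2} for $p=3$, and to Kim and Madapusi Pera \cite{KM} for $p=2$. We use the following properties.

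\begin{itemize}
\item[(S1)] $\sS$ is a separated regular Deligne--Mumford stack, flat and of finite type over $\Z$, of relative dimension $20$. It is smooth over $\Z$ outside finitely many points in characteristic $3$, where the fiber has ordinary quadratic singularities.

\item[(S2)] There are lisse sheaves $\bL_\ell$ on $\sS_{\Z[1/\ell]}$ with fiber $L\otimes\Z_\ell$. The covers of prime-to-$p$ level extend to finite \'etale covers of $\sS_{\Z_{(p)}}$, compatibly with the prime-to-$p$ Hecke correspondences. The cover of principal level $\ell^2$ is a scheme.

\item[(S3)] Let $\sS^p$ be the limit of these covers. If $T$ is a regular formally smooth $\Z_{(p)}$-scheme, then every morphism $T_\Q\to\sS^p$ extends to $T$.

\item[(S4)] $\sS^{\rm sp}_{\Z_{(p)}}$ has a proper morphism to a moduli stack of polarized abelian varieties. The pull-back of the universal abelian scheme is isogenous to a power of $A$.

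\item[(S5)] The geometric fibers of $\sS\to{\rm Spec}(\Z)$ are irreducible.
\end{itemize}

Properties (S1)--(S4) are part of the constructions just cited. For (S5), observe that the geometric fibers are normal by (S1). For a model of Hodge type with geometrically reduced special fiber, the geometric special and generic fibers have the same connected components \cite[Cor.~4.1.11]{MP3}. We apply this to a cover of $\sS^{\rm sp}_{\Z_{(p)}}$ of neat level. Since $\sS_\C$ is connected, so is $\sS_{\bar\F_p}$.
\end{para}

\begin{para}\label{special}
We recall special endomorphisms from \cite[\S\S 4.3, 4.5]{AGHM}. To a geometric point $s$ of $\sS$ one attaches a positive definite lattice $(V(s),Q)$ inside ${\rm End}(A_s)$. It has isometric realizations $V(s)\to\bL_{\ell,s}$, for $\ell$ different from the characteristic, and these are compatible with specialization. For a complex point given by $w\in D$, we have $V(s)=L\cap w^\perp$. For $s$ over $\bar\F_p$, the image of $V(s)$ is fixed by a power of Frobenius.

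For each $\mu\in L^\vee/L$ there is also a subset $V_\mu(s)\subset V(s)_\Q$, with $V_0(s)=V(s)$. Over $\C$ it is $(\mu+L)\cap w^\perp$. For $m>0$, the pairs $(s,x)$ with $x\in V_\mu(s)$ and $Q(x)=m$ are the points of a stack $\cZ(m,\mu)$ which is finite over $\sS^{\rm sp}$. Since $L$ is self-dual at $2$, this stack is flat over $\Z$ \cite[Prop.~4.5.8]{AGHM}. Hence $\cZ_6$ is the image of $\cZ(1,0)$, and $\cZ_2$ is the image of $\cZ(1/3,\mu)$ for $\mu\neq0$.

Since $3L^\vee\subset L$, specialization from characteristic $0$ gives:
\begin{equation}\label{short}
s\in\cZ_2\cup\cZ_6\quad\Longrightarrow\quad V(s)\text{ contains a vector with }Q(x)\in\{1,3\}.
\end{equation}
\end{para}

\subsection{The period map}

The following theorem collects what we need in characteristic $0$.

\begin{thm}\label{charzero}
{\rm a)} The period map $\cM_\C\to\sS_\C$ descends to $\iota_\Q:\cM_\Q\to\sS_\Q$. The tautological isometries $P_\ell\simeq\iota^*\bL_\ell$ also descend to $\Q$.

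{\rm b)} The morphism $\iota_\Q$ is an open immersion of stacks.

{\rm c)} The complement of its image is $(\cZ_2\cup\cZ_6)_\Q$.
\end{thm}

Part (a) is in \cite[\S 5, \S 6.13]{MP1}; see also \cite{An}. Part (b) is Voisin's theorem \cite{Vo}, in the form which includes automorphisms \cite{Zh}. Part (c) is the theorem of Laza \cite{La} and Looijenga \cite{Lo}.

\begin{prop}\label{extend}
The morphism $\iota_\Q$ extends to $\iota:\cM\to\sS$, and $P_\ell\simeq\iota^*\bL_\ell$ over $\Z[1/\ell]$.
\end{prop}

\begin{proof}
We follow the argument given for K3 surfaces in \cite[\S 5]{MP1}. Since $\sS$ is separated and Deligne--Mumford, an extension of a given morphism over a normal $\Z$-flat base is unique up to unique isomorphism. It is therefore enough to extend $\iota_\Q$ over each affine scheme $T$ which is \'etale over $\cM_{\Z_{(p)}}$, for each $p$.

The pull-back of $\sS^p$ to $T_\Q$ is a pro-\'etale torsor under the prime-to-$p$ part of $\mathsf K$. By Theorem \ref{charzero} (a), its monodromy is that of $\prod_{\ell\neq p}P_\ell$. Hence it extends to a torsor $T'\to T$. By (S3), the morphism $T'_\Q\to\sS^p$ extends to $T'$. The extension is equivariant, so it descends to $T\to\sS$. The isomorphisms of lisse sheaves extend because $\cM$ is normal.
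\end{proof}

\section{Families with constant cohomology}

\subsection{Rigidity of ordinary cubics}

\begin{prop}\label{rigid}
Let $B$ be a smooth, affine, geometrically connected curve over $\F_q$. Let $f:X\to B$ be a family of smooth cubic fourfolds, given by an equation with coefficients in $\cO(B)$. Suppose that $R^4f_*\Q_\ell$ is geometrically constant and that some fiber is ordinary. Then the Kodaira--Spencer map $T_B\to R^1f_*T_{X/B}$ is zero.
\end{prop}

This is close to the theory of ordinary crystals in \cite{De2}. The first step of the proof is a standard comparison of compatible coefficient objects; see for example \cite[\S 3.4]{DA}.

\begin{proof}
\emph{Step 1: The $F$-isocrystal is constant.} Since $f$ is smooth and projective, the convergent $F$-isocrystal $R^4f_{{\rm cris}*}\cO[1/p]$ comes from an overconvergent $F$-isocrystal $\cE$ on $B$ (\cite{MT}, \cite{Lz}). At each closed point, $\cE$ and $R^4f_*\Q_\ell$ have the same characteristic polynomial of Frobenius \cite{KaM}. So both are pure of weight $4$, and they have the same $L$-function. In either theory, this is
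\[
\det(1-tF\,|\,H^1_c)\big/\det(1-tF\,|\,H^2_c),
\]
where $H^1_c$ has weights $\leq5$ and $H^2_c$ is pure of weight $6$. (See \cite{De3} for the $\ell$-adic case, and \cite{EL}, \cite{Ke} for rigid cohomology.) There is no cancellation, so $\dim H^2_c$ is the number of poles of the $L$-function.

On the $\ell$-adic side, this number is $23$ by hypothesis. By Poincar\'e duality, $\cE^\vee$ has $23$ independent horizontal sections. Since its rank is $23$, it is constant, and so is $\cE$.

\emph{Step 2: The Hodge bundle has a horizontal section.} Put $k=\bar\F_q$. Choose a $p$-adically complete smooth $W(k)$-algebra $\mathcal A$ which lifts $\cO(B_k)$, together with a lift of Frobenius. Lift the equation of $X$ to $\mathcal A$, and let $N$ be $H^4_{\rm dR}$ of the resulting smooth cubic. This is a finite projective $\mathcal A$-module with a connection $\nabla$ and a semilinear Frobenius $\phi$. We have $N/pN=H^4_{\rm dR}(X_k/B_k)$.

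By Step 1, $N[1/p]$ is generated by a $\phi$-stable $W(k)[1/p]$-space of horizontal sections, and this space is isomorphic to $H^4_{\rm cris}(X_b/W(k))[1/p]$ for every $b\in B(k)$. Take $b$ with $X_b$ ordinary. The slope $3$ occurs, so there is a non-zero $e\in N[1/p]$ with
\[
\nabla e=0,\qquad \phi(e)=p^3e.
\]
After multiplying by a power of $p$, we may assume that $e\in N$ and $e\notin pN$. Let $\bar e\neq 0$ be its image in $N/pN$.

Let $\kappa$ be the perfect closure of the function field of $B_k$. The Frobenius-equivariant map $\mathcal A\to W(\kappa)$ identifies $N\otimes_{\mathcal A}W(\kappa)$ with $N_\kappa=H^4_{\rm cris}(X_\kappa/W(\kappa))$. By \ref{hodge}, the theorem of Mazur and Ogus \cite[Th.~8.26]{BO} applies to $X_\kappa$. It says that the image of $\phi^{-1}(p^iN_\kappa)$ in $H^4_{\rm dR}(X_\kappa/\kappa)$ is $\Fil^i$. Hence $\bar e$ lies in $\Fil^3$ at the generic point of $B_k$. As $\Fil^3$ is a subbundle, $\bar e$ is a non-zero horizontal section of the line bundle $\Fil^3=R^1f_*\Omega^3_{X_k/B_k}$.

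\emph{Step 3.} It follows that the linear map
\[
T_B\otimes R^1f_*\Omega^3_{X/B}\longrightarrow R^2f_*\Omega^2_{X/B}
\]
induced by $\nabla$ is zero. This map is contraction with the Kodaira--Spencer class \cite[1.4.1.7]{Ka}. By Lemma \ref{torelli}, that class is zero.
\end{proof}

\subsection{The special fibers are not contracted}

\begin{para}\label{level}
Fix $p$ and $\ell$. Let $S\to\sS_{\Z_{(p)}}$ be the cover of principal level $\ell^2$, which is a scheme by (S2). Set $\cX=\cM\times_{\sS}S$, and let $j:\cX\to S$ be the projection. The stack $\cX$ is finite \'etale over $\cC_{\Z_{(p)}}$.
\end{para}

\begin{prop}\label{dominant}
The morphism $j$ sends each generic point $\eta$ of $\cX_{\F_p}$ to a generic point of $S_{\F_p}$.
\end{prop}

\begin{proof}
By (C2) and (C3), $\eta$ has an irreducible open neighborhood $Y$ in $\cX_{\F_p}$ which is a scheme and parametrizes ordinary cubics. Both $Y$ and $S_{\F_p}$ have dimension $20$. Suppose that $j(\eta)$ is not generic. Then the non-empty fibers of $Y_{\bar\F_p}\to S_{\bar\F_p}$ have positive dimension. Choose a smooth, connected, locally closed curve $B$ in the fiber over a closed point.

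After replacing $B$ by an affine curve which is \'etale over it, the family of cubics over $B$ is given by an equation. The curve and the family descend to a finite field. Since $B\to\cC_{\bar\F_p}$ is unramified, the Kodaira--Spencer map is injective. Since $B$ maps to a point of $S$, the sheaf $P_\ell\simeq\iota^*\bL_\ell$ is geometrically constant on $B$, and so is $R^4f_*\Q_\ell$. This contradicts Proposition \ref{rigid}.
\end{proof}

\section{The image of the period map}

\subsection{Proof of Theorem \ref{thmA}}

Fix $p$, and consider $j:\cX\to S$ as in \ref{level}. We check the hypotheses of Proposition \ref{criterion}. The scheme $S$ is regular by (S1), and $j_\Q$ is a dense open immersion by Theorem \ref{charzero}. Condition (a) follows from (C2), and condition (b) is Proposition \ref{dominant}. The coarse space of $\cX$ is finite over that of $\cC_{\Z_{(p)}}$, so it is affine by (C1).

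Hence $j$ is an open immersion whose complement has pure codimension one. Both properties descend along the finite \'etale cover $S\to\sS_{\Z_{(p)}}$. As $p$ is arbitrary, $\iota$ is an open immersion, and $\cZ=\sS\smallsetminus\iota(\cM)$ has pure codimension one.

Suppose that an irreducible component of $\cZ$ does not meet $\sS_\Q$. Then it is an irreducible component of some $\sS_{\F_p}$. By (S5), it is all of $\sS_{\F_p}$. This is impossible, since there are smooth cubic fourfolds in characteristic $p$. So $\cZ$ is the closure of $\cZ_\Q$, and $\cZ=\cZ_2\cup\cZ_6$ by Theorem \ref{charzero} (c). \qed

\medskip

From now on, we regard $\cM$ as an open substack of $\sS$. By (S5), its geometric fibers are irreducible.

\subsection{Invariants of cubic forms}

\begin{para}
Set $\sS^\circ=\sS\smallsetminus\cZ_2$, and let $D^\circ\subset D$ be the inverse image of $\sS^\circ_\C$. The line bundle $\cO(2)$ on $H$ is ${\rm PGL}_6$-equivariant, so it defines a line bundle $\lambda$ on $\cC$ and on $\cM$. Elements of $R_{2k}$ give sections of $\lambda^k$. The Griffiths residue gives an isomorphism $\theta:\lambda\xrightarrow{\sim}\omega$ over $\cM_\C$. Looijenga's theorem \cite[Th.~4.1]{Lo} says that $\theta$ induces isomorphisms
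\begin{equation}\label{looijenga}
R_{2k}\otimes\C\xrightarrow{\ \sim\ }H^0(D^\circ,\omega^k)^\Gamma .
\end{equation}
The forms on the right are holomorphic on $\sS^\circ_\C$ and algebraic on the dense open $\cM_\C$. So they are algebraic sections over $\sS^\circ_\C$.
\end{para}

\begin{lemma}\label{scale}
After multiplication by a constant in $\C^\times$, the isomorphism $\theta$ comes from an isomorphism $\lambda\simeq\omega$ over $\cM$.
\end{lemma}

\begin{proof}
We first show that the units on $\cM_\C$ are constant. The pull-back $H'\to H_\C$ of $\cM\to\cC$ is a connected double cover. The normalization of $\PP^{55}_\C$ in $H'$ is therefore branched along the discriminant, which is irreducible. So $H'$ is the complement of one irreducible divisor in a normal projective variety, and it has only constant units.

It follows that the line spanned by $\theta$ in $H^0(\cM_\Q,\lambda^{-1}\otimes\omega)\otimes\C$ is stable under ${\rm Aut}(\C)$. We may thus assume that $\theta$ is defined over $\Q$. Its divisor on $\cM$ is then vertical. The fibers of $\cM$ are reduced and irreducible, so this is the divisor of a rational number, and we divide $\theta$ by that number.
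\end{proof}

\begin{para}
\emph{Proof of Theorem \ref{thmC}.} Normalize $\theta$ as in Lemma \ref{scale}. Let $F\in R_{2k}\otimes\C$, and let $G$ be its image under (\ref{looijenga}). We must show that $F\in R_{2k}$ if and only if $G\in H^0(\sS^\circ,\omega^k)$. Each of these conditions implies:
\begin{itemize}
\item[$(*)$] The section of $\lambda^k\simeq\omega^k$ over $\cM_\C$ given by $F$ comes from a section over $\cM$.
\end{itemize}
Conversely, assume $(*)$. Then $F$ and $G$ are fixed by ${\rm Aut}(\C)$, so they are defined over $\Q$. The polynomial $F$ is integral at the generic point of each $\PP^{55}_{\F_p}$, so it has integer coefficients. The section $G$ is regular on $\sS^\circ_\Q\cup\cM$. By (S5), this contains every point of codimension one of the regular stack $\sS^\circ$. Hence $G$ is regular on $\sS^\circ$. \qed
\end{para}

\section{Applications}

\subsection{Good reduction}

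\begin{lemma}\label{valuative}
Let $\cO$ be a strictly henselian discrete valuation ring in which $\ell$ is invertible, with fraction field $K$. Let $x\in\sS(K)$ be such that $x^*\bL_\ell$ is constant. Then $x$ extends to a point of $\sS(\cO)$.
\end{lemma}

\begin{proof}
Choose $p\neq\ell$ such that $\cO$ is a $\Z_{(p)}$-algebra, and let $S$ be as in \ref{level}. Since $x^*\bL_\ell$ is constant, $x$ lifts to $y\in S(K)$.

Over a finite extension of $K$, the point $x$ lifts to $\sS^{\rm sp}$. The Galois group then acts on the $\ell$-adic Tate module of $A_x$ through the kernel of ${\rm GSpin}\to{\rm SO}$, that is, by scalars. These scalars are $\pm1$, because they preserve the Weil pairing of a polarization. By the N\'eron--Ogg--Shafarevich criterion, $A_x$ has potentially good reduction. By (S4) and the finiteness of $S\to\sS_{\Z_{(p)}}$, the point $y$ extends over the valuation ring $\cO'$ of a finite extension of $K$.

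This $\cO'$-point lies in an affine open subscheme of $S$. The values at $y$ of the functions on this subscheme lie in $K\cap\cO'=\cO$. So $y\in S(\cO)$.
\end{proof}

\begin{para}
\emph{Proof of Theorem \ref{thmB}.} A Severi--Brauer scheme over $\cO$ with trivial generic fiber is trivial. So $X$ has a smooth cubic model if and only if its point of $\cC(K)$ extends to $\cC(\cO)$. Such an extension is unique up to unique isomorphism, since $\cC$ is separated. By \'etale descent, we may replace $\cO$ by its strict henselization.

If $X$ has a smooth model, then (1) holds by smooth proper base change. Now assume (1). Then $X$ can be oriented, and by Lemma \ref{valuative} its period point extends to $x\in\sS(\cO)$. Since $\cM\to\cC$ is finite and $\sS$ is separated, $X$ has a smooth cubic model if and only if $x$ factors through the open substack $\cM$. By Theorem \ref{thmA}, this is condition (2). In particular, (2) does not depend on the orientation.

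Suppose that the original residue field is finite and that (2) fails. Let $s$ be the closed point of $x$. By (\ref{short}), $V(s)\neq0$. So $\bL_{\ell,s}$ contains a non-zero vector which is fixed by a power of Frobenius. The point $x$ is defined over an \'etale extension of the original ring, and it identifies $\bL_{\ell,s}$ with $H^4_{\rm prim}(X_{\bar K},\Z_\ell(2))$, compatibly with a power of Frobenius. This proves the last assertion. \qed
\end{para}

\subsection{Cubic fourfolds over finite fields}

\begin{para}
Let $s\in\sS(\bar\F_p)$ and $\ell\nmid 6p$. Each self-dual lattice $\Lambda\subset\bL_{\ell,s}\otimes\Q$ gives a Hecke translate $s_\Lambda$ of $s$, together with an $\ell$-power quasi-isogeny between the Kuga--Satake varieties. Under this quasi-isogeny,
\[
\bL_{\ell,s_\Lambda}=\Lambda,\qquad V(s_\Lambda)=V(s)[1/\ell]\cap\Lambda,
\]
and suitable powers of the two Frobenius elements agree.
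\end{para}

\begin{prop}\label{hecke}
Suppose that $V(s)$ has rank less than $22$. Then, for every sufficiently large $\ell$, some $s_\Lambda$ is the period point of a smooth cubic fourfold.
\end{prop}

\begin{proof}
We use a Kneser neighbor of $\bL=\bL_{\ell,s}$. Let $\Sigma$ be the finite set of $x\in V(s)$ with $Q(x)\in\{1,3\}$. Take $\ell$ prime to the discriminant of $V(s)$. Then $V(s)/\ell$ embeds in $\bL/\ell$ as a proper subspace, and so $V(s)[1/\ell]\cap\bL=V(s)$.

The space $\bL/\ell$ has $\ell^{21}+O(\ell^{20})$ isotropic vectors, and any hyperplane contains $O(\ell^{20})$ of them. So, for $\ell$ large, there is an isotropic vector which does not lie in $V(s)/\ell$ and is not orthogonal to any element of $\Sigma$. Lift it to an isotropic vector $v\in\bL$. The lattice
\[
\Lambda=\Z_\ell\cdot\ell^{-1}v+\{y\in\bL\ |\ (y,v)\equiv0\bmod\ell\}
\]
is self-dual. Let $x=a\ell^{-1}v+y$ be an element of $V(s_\Lambda)$. Then $\ell x$ lies in $V(s)$ and is congruent to $av$ modulo $\ell$. By the choice of $v$, we have $\ell\,|\,a$. Hence $x\in V(s)$ and $(x,v)\equiv0\bmod\ell$, so $x\notin\Sigma$. By (\ref{short}), $s_\Lambda$ does not lie on $\cZ_2\cup\cZ_6$. Now apply Theorem \ref{thmA}.
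\end{proof}

\begin{para}
\emph{Proof of Corollary \ref{corD} (a).} The Witt index of $L\otimes\Q_p$ is $11$ if $p\equiv1\bmod3$, and is $10$ otherwise. So $G={\rm GSpin}(L\otimes\Q_p)$ is quasi-split, and it has a Levi subgroup with a factor ${\rm GL}_h$. The basic admissible class of this Levi subgroup gives an admissible Newton class for $G$. Its slopes on $L$ are $\pm\nu_1,\ldots,\pm\nu_{11}$, where $\nu_i=1/h$ for $i\leq h$ and $\nu_i=0$ for $i>h$. For a Shimura variety of Hodge type which is quasi-split at $p$, every admissible Newton stratum is non-empty \cite[Th.~1]{KMS}. Choose a point $s$ of this stratum, defined over some $\F_q$.

Let $\alpha_1^{\pm1},\ldots,\alpha_{11}^{\pm1}$ be the eigenvalues of Frobenius on $\bL_{\ell,s}$. Up to sign, its eigenvalues on $H^1(A_s)$ are the numbers $q^{1/2}\prod_i\alpha_i^{\pm1/2}$. On the other hand, the slopes of $A_s$ are the numbers $\frac12+\frac12\sum_i\pm\nu_i$. In both lists, all choices of signs occur equally often. The multiset of signed sums $\sum_i\pm a_i$ of real numbers determines the multiset of the $|a_i|$. Hence the $\alpha_i^{\pm 1}$ have valuations $\pm\nu_i$, for a $p$-adic valuation in which $q$ has valuation $1$.

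In particular, $V(s)$ has rank at most $22-2h$. By Proposition \ref{hecke}, there is a smooth cubic fourfold whose Frobenius eigenvalues on $P_\ell$ are the $\alpha_i^{\pm n}$, for some $n\geq1$. By \cite{KaM}, its crystalline cohomology has the required slopes. \qed
\end{para}

\begin{para}
\emph{Proof of Corollary \ref{corD} (b).} Once $\iota$ is known to be open at $p$, the argument of \cite{MP1} applies. By the weak Lefschetz theorem, we need only consider the primitive part of $H^4$, and we may pass to $\bar\F_p$. Let $s$ be the period point of the cubic $X$. By Tate's theorem for special endomorphisms (\cite[Th.~6.4]{MP1}, and \cite[Appendix A]{KM} for $p=2$), $V(s)$ spans the space of vectors in $\bL_{\ell,s}\otimes\Q$ which are fixed by a power of Frobenius.

Let $x\in V(s)$ be non-zero. Since $\cZ(Q(x),0)$ is flat over $\Z$, the pair $(s,x)$ lifts to a discrete valuation ring of mixed characteristic. Since $\cM$ is open in $\sS$, this lift is the period point of a lift of $X$. On the generic fiber, $x$ is a Hodge class, so it is algebraic by Zucker's theorem \cite{Zu}. Specializing the cycle shows that the class of $x$ on $X$ is algebraic. \qed
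\end{para}

\end{document}
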